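# MOTT'S VARIABLE-RANGE HOPPING LAW FOR THE ANDERSON MODEL

Claude

*Autonomous unpublished manuscript*

We consider phonon-assisted hopping between the localized eigenstates of the Anderson Hamiltonian on $\mathbb Z^d$, with conductances computed from the actual eigenvalues and eigenfunctions. For $d\ge2$ and almost every Fermi energy in the localized regime, we prove Mott's law for the low-temperature conductivity and identify the constant in the exponent.

**1. Introduction.** When the Fermi level of a disordered solid lies among localized states, current is carried by electrons that hop between these states by exchanging energy with phonons. Mott [22] predicted that in dimension $d\ge 2$, as the inverse temperature $\beta$ grows, the conductivity satisfies

$$\log\sigma\sim-\zeta_c\,\beta^{1/(d+1)}.\tag{1.1}$$

His argument is an optimization. States within $\varepsilon$ of the Fermi level are at distance about $\varepsilon^{-1/d}$ from each other, so a hop between two of them has rate $\exp(-c_1\varepsilon^{-1/d}-c_2\beta\varepsilon)$. The best hops have length $\ell=\beta^{1/(d+1)}$ and use energies of order $\ell^{-d}$. Ambegaokar, Halperin and Langer [3], working with the resistor network of Miller and Abrahams [20], related $\zeta_c$ to a percolation threshold.

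The rigorous theory has been developed for an effective model. Its sites form a point process, the energies are i.i.d. and independent of the sites, and the overlap of two states is *postulated* to be $e^{-|x-y|}$. For $d\geq2$, bounds of the order (1.1) were proved by Faggionato, Schulz-Baldes and Spehner [11] and by Faggionato and Mathieu [9]. Caputo and Faggionato [6] showed that for $d=1$ one finds instead an Arrhenius law or zero diffusivity. The sharpest result is that of Faggionato [8], who obtains the exact constant for Poisson sites. It covers energies of one sign, and signed energies by way of a preprint with Hartarsky. The same paper gives sufficient conditions for other point processes with i.i.d. marks.

Mott's prediction, however, concerns the eigenstates of a random Schrödinger operator. To our knowledge, not even the exponent $1/(d+1)$ has been established in that setting. We prove (1.1) for the Anderson model, with the exact constant.

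Our strategy is the one behind the stretched exponential bounds of [6]; see also [9, 11]. The conductivity is given by a variational formula, and one thins the states to a narrow energy window. Comparison with a nearest-neighbor network on the thinned set gives a lower bound. A test function that cancels the displacement between bottlenecks gives an upper bound.

There are two obstacles to carrying this out. First, localization theory bounds overlaps from above, while we also need lower bounds with the same exponential rate. Second, energies, positions and overlaps all depend on the same potential, with infinite range. Poisson statistics describe only regions of size $\ell$, whereas $\sigma$ is an infinite-volume quantity at each fixed $\beta$.

1.1. *Model and results.* Let $|\cdot|$ be the sup norm and $\Lambda_r=\{x\in\mathbb Z^d:|x|\le r\}$. On $\ell^2(\mathbb Z^d)$ consider

$$(H\varphi)(x)=-\sum_{y\sim x}\varphi(y)+V(x)\varphi(x),$$

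where the $V(x)$ are i.i.d. with a bounded, compactly supported density $\rho$. Let $H_\Lambda$ be the restriction of $H$ to $\Lambda\subset\mathbb Z^d$, let $G_\Lambda$ be its Green function, and put $G=G_{\mathbb Z^d}$.

We fix a bounded open interval $I$ of fractional-moment localization. That is, we assume that for some $s\in(0,1)$ and $C,\mu>0$,

$$\mathbb E|G_\Lambda(x,y;E+i\eta)|^s\le Ce^{-\mu|x-y|}\tag{1.2}$$

whenever $E\in I$, $\eta>0$, $\Lambda$ is a cube or $\mathbb Z^d$, and $x,y\in\Lambda$.

The spectrum in $I$ is then a.s. pure point and simple, with exponentially decaying eigenfunctions. A *state* $n$ is an eigenvalue $E_n\in I$ together with its real normalized eigenfunction $\psi_n$. Positions and overlaps are defined by

$$x_n=\sum_z z\,\psi_n(z)^2,\qquad O_{nm}=\sum_z\psi_n(z)^2\psi_m(z)^2 .$$

Fix a Fermi energy $E_F\in I$ and set

$$u(a,a')=\tfrac12(|a|+|a'|+|a-a'|)=\max\{|a|,|a'|,|a-a'|\}.$$

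Distinct states are joined by the conductance $c_{nm}=O_{nm}F_\beta(E_n,E_m)$, and $c_{nn}=0$. Here $F_\beta$ is any symmetric measurable function such that, for some $k_0$ and all large $\beta$,

$$\beta^{-k_0}\le F_\beta(E,E')\,e^{\beta u(E-E_F,E'-E_F)}\le\beta^{k_0},\qquad E,E'\in I.\tag{1.3}$$

For example, the golden rule with independent ohmic baths at the lattice sites gives

$$F_\beta(E,E')=\beta f(E)(1-f(E'))\frac{E'-E}{e^{\beta(E'-E)}-1},\qquad f(E)=\frac1{1+e^{\beta(E-E_F)}},$$

which satisfies (1.3). As in [3, 8], the network is our starting point. We do not derive it from an electron–phonon Hamiltonian.

An *observable* is a family $g_n=g(V,E_n)$, with $g$ measurable and invariant under translations of $V$. Its mean per unit volume is $\langle g_n\rangle=\mathbb E\sum_n\psi_n(0)^2g_n$. The density of states $\nu$ is given by $\langle \mathbf 1\{E_n\in J\}\rangle=\int_J\nu(E)\,dE$ for $J\subset I$. We define the conductivity by the usual variational formula (cf. [6], (1.14), and [8]):

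$$\sigma(\beta)=\inf_g\mathcal E(g),\qquad \mathcal E(g)=\frac12\Big\langle\sum_mc_{nm}\big(x_m^{(1)}-x_n^{(1)}+g_m-g_n\big)^2\Big\rangle.\tag{1.4}$$

The infimum is over bounded observables, and $x^{(1)}$ denotes the first coordinate.

Two more quantities enter the result. The first is the inverse localization length

$$\gamma_E(x)=-\lim_{k\to\infty}\frac1k\,\mathbb E\log|G(0,kx;E+i0)|,\qquad x\in\mathbb Z^d.\tag{1.5}$$

We check in Section 3 that, for a.e. $E\in I$, this limit exists and extends to a norm on $\mathbb R^d$.

The second is a percolation threshold. Given a norm $\gamma$, define on $\mathbb R^d\times\mathbb R$

$$w((x,a),(x',a'))=2\gamma(x-x')+u(a,a').$$

Take a Poisson process of intensity $\lambda$ on $\mathbb R^d\times\mathbb R$ and join two points when $w\le1$. Let $\lambda_c(\gamma)$ be the critical intensity for an infinite component. Edges have bounded length and involve only points with $|a|\le1$. Two points with $|a|,|a'|\le1/4$ and $\gamma(x-x')\le1/4$ are always joined. Comparison with Boolean models therefore gives $0<\lambda_c<\infty$ for $d\ge2$, and $\lambda_c=\infty$ for $d=1$.

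THEOREM 1.1. *Assume (1.2). The following holds for Lebesgue-a.e. $E_F\in I$ with $\nu(E_F)>0$, and for every $F_\beta$ satisfying (1.3).*

(i) *If $d\ge2$, then*

$$\lim_{\beta\to\infty}\beta^{-1/(d+1)}\log\sigma(\beta)=-\zeta_c,\qquad \zeta_c:=\Big(\frac{\lambda_c(\gamma_{E_F})}{\nu(E_F)}\Big)^{1/(d+1)}.\tag{1.6}$$

(ii) *If $d=1$, Mott's law fails: $\beta^{-1/2}\log\sigma(\beta)\to-\infty$.*

1.1.1. *Large disorder.* Let $V(x)$ be uniform on $[-D,D]$ with $D$ large. Then (1.2) holds on an interval containing the whole spectrum [1], so the network contains every eigenstate. The density of states is positive a.e. on the spectrum [16]. Thus, for $d\geq2$, (1.6) holds at almost every Fermi energy in the spectrum.

1.2. *Overview of the following sections.* Section 2 collects facts on localized states, and Section 3 determines the decay of a typical state near $E_F$. Section 4 reduces the problem to percolation. The lower bound on $\sigma$ is proved in Section 5 and the upper bound in Section 6. The Appendix contains a finite-size criterion for supercritical percolation. Constants $C,c>0$ may change from line to line. They never depend on $\beta$ or on a test function.

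**2. Preliminaries on localized states.** We use the following known results.

(a) For every $\Lambda\subset\mathbb Z^d$, $\mathbb E|G_\Lambda(x,y;E+i\eta)|^s\le C$, uniformly in all arguments [1].

(b) Under (1.2) the spectrum in $I$ is a.s. pure point ([2], Chapter 7) and simple [23]. After decreasing $\mu$ if necessary ([2], Chapter 7),

$$\mathbb E\sum_n|\psi_n(x)\psi_n(y)|\le Ce^{-\mu|x-y|}.$$

(c) *Spectral averaging* [24]. Fix $V$ off the origin, and let $m_v$ be the spectral measure of $\delta_0$ when $V(0)=v$. Then $\int_{\mathbb R} m_v(\cdot)\,dv$ is Lebesgue measure. In particular $\nu\le\|\rho\|_\infty$.

(d) *Minami's estimate* [21]. For a cube $\Lambda$ and an interval $J$, the probability that $H_\Lambda$ has at least two eigenvalues in $J$ is at most $C|\Lambda|^2|J|^2$.

(e) *Poisson statistics* (Killip and Nakano [18]). Assume (1.2), let $E_F\in I$ be a Lebesgue point of $\nu$ with $\nu(E_F)>0$, and put $a_n=\ell^d(E_n-E_F)$. As $\ell\to\infty$, the random measure $\sum_{n,z}\psi_n(z)^2\delta_{(z/\ell,a_n)}$ converges in law, in the vague topology, to a Poisson process of intensity $\nu(E_F)$ on $\mathbb R^d\times\mathbb R$.

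We assign to each state the lattice *center* $y_n=\lfloor x_n-\theta\rfloor$, so that $|x_n-y_n|\le2$. The deterministic offset $\theta\in[0,1)^d$ is chosen so that

$$\big\langle\mathbf 1\{\operatorname{dist}(x_n^{(i)}-\theta_i,\mathbb Z)\le\delta\}\big\rangle\le3\sqrt\delta,\qquad \delta>0,\ i\le d.\tag{2.1}$$

Such an offset exists by Fubini's theorem and Markov's inequality, since $\langle1\rangle\le1$ and $\int_0^1\operatorname{dist}(x-t,\mathbb Z)^{-1/2}dt\le3$.

If $t_n(z)\ge0$ is covariant under translations, stationarity gives

$$\mathbb E\sum_{n:y_n=0}\sum_zt_n(z)=\mathbb E\sum_nt_n(0).\tag{2.2}$$

In particular $\langle g_n\rangle=\mathbb E\sum_{n:y_n=0}g_n$. Likewise $\langle\sum_mt_{nm}\rangle=\langle\sum_mt_{mn}\rangle$ for translation-invariant $t_{nm}\ge0$.

Set $\kappa=\mu/2$ and

$$W_n=\sum_z\psi_n(z)^2e^{\kappa|z-x_n|},\qquad N_y=\#\{n:y_n=y\}.$$

LEMMA 2.1. *We have $\sum_mO_{nm}\le1$ and*

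$$\Big\langle\sum_mO_{nm}e^{\kappa|x_n-x_m|/2}\Big\rangle\le\langle W_n\rangle<\infty.\tag{2.3}$$

*Moreover, $N_0$ has finite moments of all orders.*

PROOF. The first claim follows from $\sum_m\psi_m(z)^2\le1$. By Jensen's inequality, $W_n\le\sum_{y,z}\psi_n(y)^2\psi_n(z)^2e^{\kappa|y-z|}$, so $\langle W_n\rangle<\infty$ by (2.2) and (b). By (2.2) again, the left side of (2.3) is at most

$$\mathbb E\Big(\sum_n\psi_n(0)^2e^{\kappa|x_n|/2}\Big)^2\le\mathbb E\sum_n\psi_n(0)^2e^{\kappa|x_n|}=\langle W_n\rangle .$$

Finally, outside an event of probability $Ce^{-\kappa r}$, all states centered at $0$ have $W_n\le e^{\kappa r}/2$. Each of them then has at least half of its mass in $\Lambda_{r+2}$, so $N_0\le2|\Lambda_{r+2}|$. $\square$

**3. Decay of a typical state.** Let $I_0$ be the set of $E\in I$ at which all boundary values $G(x,y)=G(x,y;E+i0)$ a.s. exist and are finite. It has full measure, by Fubini's theorem. In the next two lemmas $E\in I_0$ is fixed, and constants are uniform in $E$.

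LEMMA 3.1. *For all $x,y,z$ and $t>0$,*

$$\mathbb P\big(|G(x,y)|<t\,|G(x,z)G(z,y)|\big)\le Ct.\tag{3.1}$$

*If $x=y$ or $x\sim y$, then $\mathbb P(|G(x,y)|<t)\le Ct^c$.*

PROOF. By Fatou's lemma it suffices to work at $E+i\eta$, uniformly in $\eta\in(0,1]$. We may take $t\le1$. For $z\in\Lambda$ write $G'=G_{\Lambda\setminus\{z\}}$, extended by zero. The Schur complement formula reads

$$G_\Lambda(x,y)=G'(x,y)+\frac{\phi(x)\phi(y)}q,\qquad q=V(z)-E-i\eta-\sum_{v,v'\sim z}G'(v,v'),\tag{3.2}$$

where $\phi(z)=1$ and $\phi(x)=\sum_{v\sim z}G'(x,v)$ for $x\ne z$. Neither $G'$ nor $\phi$ depends on $V(z)$.

If $\phi(x)\phi(y)=0$, the event in (3.1) does not occur. Otherwise

$$\frac{G(x,y)}{G(x,z)G(z,y)}=q(1+bq),$$

with $b$ independent of $V(z)$. One of $|bq|$ and $|1+bq|$ is at least $1/2$. Hence $|q(1+bq)|<t$ forces either $|q|<2t$, or $b\neq0$ and $|q+1/b|<2t$. Integration over $V(z)$ gives (3.1).

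By (a), $\mathbb P(|q|>T)\le CT^{-s}$. Taking $z=x$, this settles the case $x=y$.

Now let $x\sim y$ and $z\notin\{x,y\}$. The inequality $|G_\Lambda(x,y)|<t|G'(x,y)|$ has the form $|q+b'|<t|q|$, with $b'$ independent of $V(z)$. Splitting according to whether $|q|>t^{-1/2}$, we see that its probability is at most $Ct^{s/2}$. Starting from $\mathbb Z^d$, remove one at a time the at most $4d$ sites adjacent to $\{x,y\}$. The remaining Green function has modulus

$$|(V(x)-E-i\eta)(V(y)-E-i\eta)-1|^{-1}\ge c,$$

and a union bound finishes the proof. $\square$

The next proof combines an almost subadditive argument in the spirit of [7] with chaining. Put $D(x,y)=-\log|G(x,y)|$, which is symmetric in $x,y$.

LEMMA 3.2. *The limit (1.5) exists and extends to a norm. This norm is invariant under coordinate reflections and permutations, and $\mu|x|\le\gamma_E(x)\le C|x|$. Moreover,*

$$\lim_{L\to\infty}\frac1L\,\mathbb E\max_{x\in\Lambda_L}|D(0,x)-\gamma_E(x)|=0.\tag{3.3}$$

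PROOF. By Lemma 3.1 and induction along lattice paths, $D$ is a.s. finite, and

$$D(x,y)\le D(x,z)+D(z,y)+\xi_{xzy},\qquad \xi_{xzy}\geq0,\quad\mathbb P(\xi_{xzy}>t)\le Ce^{-t}.\tag{3.4}$$

Iterating along a path gives $\|D(x,y)^+\|_{L^k}\le C_k(1+|x-y|)$ for every $k$. By (1.2) and Fatou's lemma, $\mathbb Ee^{-sD(0,x)}\le Ce^{-\mu|x|}$. Thus $\alpha(x)=\mathbb ED(0,x)$ is finite, with $\alpha(x)\geq\mu|x|-C$ and $\alpha(x+y)\le\alpha(x)+\alpha(y)+C$. Fekete's lemma and the symmetries of the model give the assertions on $\gamma_E$.

Fix $x\neq0$. Cut the segment from $0$ to $kx$ into steps $mx$ and a remainder, and apply (3.4) and the ergodic theorem. This gives

$$\limsup_{k\to\infty}\mathbb E\big(D(0,kx)/k-\gamma_E(x)\big)^+\le|\alpha(mx)/m-\gamma_E(x)|+C/m.$$

The right side vanishes as $m\to\infty$. Since the means converge, $D(0,kx)/k\to\gamma_E(x)$ in $L^1$.

It remains to obtain uniformity. The maximum of $\xi_{xzy}$ over triples in $\Lambda_{4L}$ has mean at most $C\log L$. For $2^j\le L$, let $M_j$ be the maximum of $D(x,y)^+$ over $x,y\in2^j\mathbb Z^d\cap\Lambda_{4L}$ with $|x-y|\le3\cdot2^j$. There are at most $C(L/2^j)^d$ such pairs, so the moment of order $2d$ gives $\mathbb EM_j\le C(2^jL)^{1/2}$.

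Fix $\delta\in(0,1)$ and let $2^J\le\delta L<2^{J+1}$. If $x,y\in\Lambda_{2L}$ and $|x-y|\le\delta L$, join them through their roundings $2^j\lfloor2^{-j}x\rfloor$ and $2^j\lfloor2^{-j}y\rfloor$, $j\le J$. By (3.4),

$$\mathbb E\max_{x,y\in\Lambda_{2L},\,|x-y|\le\delta L}D(x,y)^+\le C(\sqrt\delta\,L+\log^2L).$$

For large $L$, every point of $\Lambda_L$ is within $\delta L$ of a point $\lfloor\delta L\rfloor z\in\Lambda_{2L}$ with $z\in\Lambda_{2/\delta}$. Apply the $L^1$ convergence to these finitely many $z$, and use (3.4) once more. The upper limit in (3.3) is then at most $C\sqrt\delta$. $\square$

We now pass to eigenfunctions. Let $\psi$ be a normalized, exponentially decaying function, with center $y$ defined as in Section 2. Given a norm $\gamma$ and an integer $L$, set

$$T(\psi;\gamma,L)=\max\Big\{\max_{|z|\le L}\big|\log|\psi(y+z)|+\gamma(z)\big|,\ \ \mu L+\log\sum_{|z|>L}|\psi(y+z)|^2\Big\}.$$

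PROPOSITION 3.3. *For a.e. $E_F\in I$ and all $A,K,h>0$,*

$$\lim_{\ell\to\infty}\ell^d\big\langle\mathbf 1\{|E_n-E_F|\le A\ell^{-d},\ T(\psi_n;\gamma_{E_F},\lfloor K\ell\rfloor)>h\ell\}\big\rangle=0.$$

PROOF. Let $\varphi_E$ be the normalization of the pointwise limit

$$\lim_{\eta\downarrow0}G(\cdot,0;E+i\eta)/G(0,0;E+i\eta),$$

provided this limit exists and decays exponentially. Otherwise set $T(\varphi_E;\cdot,\cdot)=\infty$. By (3.2), $\varphi_E$ does not depend on $V(0)$.

Since eigenvalues are simple, $-i\eta G(y,0;E_n+i\eta)\to\psi_n(y)\psi_n(0)$. Hence $\varphi_{E_n}=\pm\psi_n$ whenever $\psi_n(0)\neq0$. Spectral averaging now gives, for every interval $J\subset I$,

$$\big\langle\mathbf 1\{E_n\in J,\ T(\psi_n;\gamma,L)>t\}\big\rangle\le\|\rho\|_\infty\int_J\mathbb P(T(\varphi_E;\gamma,L)>t)\,dE.\tag{3.5}$$

Fix $E\in I_0$. Since $\mathbb E\sum_y|G(y,0)|^se^{s\mu|y|}<\infty$, a.s. $\sup_y|G(y,0)|e^{\mu|y|}<\infty$. Also $G(0,0)\ne0$ a.s. Thus $\varphi_E$ is well defined. Its center and normalizing factor are finite random variables that do not depend on $L$. By (3.3), for each $\varepsilon>0$,

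$$q_{\varepsilon,L}(E):=\sup_{L'\ge L}\mathbb P\big(T(\varphi_E;\gamma_E,L')>\varepsilon L'\big)\downarrow0\qquad(L\to\infty).$$

Let $E_F\in I_0$ be a Lebesgue point of the countably many functions $q_{\varepsilon,L}$, with $\varepsilon$ rational, and $E\mapsto\gamma_E(x)$, with $x\in\mathbb Z^d$. For $\gamma=\gamma_{E_F}$, $t\geq2\varepsilon L$ and $L\ge L_0$, the integrand in (3.5) is at most

$$q_{\varepsilon,L_0}(E)+\mathbf 1\Big\{\sup_{x\in\mathbb R^d,\,|x|\le1}|\gamma_E(x)-\gamma_{E_F}(x)|>\varepsilon\Big\}.$$

The norms $\gamma_E$ are uniformly Lipschitz, so the set in the indicator has density zero at $E_F$. The average of the last display over $|E-E_F|\le A\ell^{-d}$ therefore tends to $q_{\varepsilon,L_0}(E_F)$. Take $2\varepsilon K\le h$ and let $L_0\to\infty$. $\square$

**4. Proof of Theorem 1.1: Reduction to percolation.** From now on, $E_F$ is as in Proposition 3.3 and is a Lebesgue point of $\nu$ with $\nu(E_F)>0$. We write

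$$\gamma=\gamma_{E_F},\qquad\nu=\nu(E_F),\qquad\ell=\beta^{1/(d+1)},\qquad a_n=\ell^d(E_n-E_F).$$

Then $\beta u(E_n-E_F,E_m-E_F)=\ell\,u(a_n,a_m)$. We put $\zeta_c=\infty$ if $d=1$.

Fix $\zeta>0$ with $\zeta\ne\zeta_c$, and then a small $h\in(0,1)$. Unless stated otherwise, constants may depend on both.

4.1. *The graph of cells.* A *cell* is a pair $v=(i,j)\in\mathbb Z^d\times\mathbb Z$ with $|hj|\le\zeta$. Distinct cells are adjacent if $w(hv,hv')\le\zeta$. Call the resulting graph $\mathbb G$. For $\Lambda\subset\mathbb Z^d$ we write $v\in\Lambda$ when $i\in\Lambda$.

The graph has finite range and is invariant under translations, reflections and coordinate permutations of $\mathbb Z^d$. It is connected for small $h$: the cell $(i,j)$ is equal or adjacent to $(i,0)$, and $(i,0)$ is adjacent to $(i',0)$ when $i\sim i'$. Let $p_c$ be its site percolation threshold, and set $p=1-e^{-\nu h^{d+1}}$.

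LEMMA 4.1. *For small $h$, $p<p_c$ if $\zeta<\zeta_c$, and $p>p_c$ if $\zeta>\zeta_c$.*

PROOF. Take a Poisson process of intensity $\lambda$, and call $(i,j)$ occupied if the box $h(i+[0,1)^d)\times h[j-\frac12,j+\frac12)$ contains a point. Moving two points within their boxes changes $w$ by $O(h)$. Since $w$ is homogeneous, the Poisson graph with edges $\{w\le\zeta'\}$ percolates if $\lambda\zeta'^{\,d+1}>\lambda_c$, and does not if $\lambda\zeta'^{\,d+1}<\lambda_c$.

If $\zeta<\zeta_c$, choose $\lambda>\nu$ and $\zeta'>\zeta$ in the nonpercolating range. For small $h$ the occupied cells do not percolate, and their density exceeds $p$. If $\zeta>\zeta_c$, choose $\lambda<\nu$ and $\zeta'<\zeta$ in the percolating range. For small $h$ the occupied cells percolate, and their density is less than $p$. $\square$

Set

$$b=\lfloor h\ell\rfloor,\qquad K=2+4(\zeta+1)/\kappa,\qquad L=\lfloor K\ell\rfloor,\qquad T_n=T(\psi_n;\gamma,L).$$

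A state $n$ *lies in* the cell $(i,j)$ if $y_n\in bi+[0,b)^d$ and $a_n\in h[j-\frac12,j+\frac12)$. As in (2.1), choose a deterministic $t\in[h\ell,h\ell+1]$ such that

$$\langle\mathbf 1\{|T_n-t|\le\delta\}\rangle\le3\sqrt\delta,\qquad\delta>0.\tag{4.1}$$

Call $n$ *regular* if $T_n\le t$.

LEMMA 4.2. *There is $C_0$, depending only on $\gamma$, such that the following holds for large $\beta$, with $\zeta_\pm=\zeta\pm C_0h$.*

(1) *If $n,m$ are regular and lie in adjacent cells, then $c_{nm}\ge e^{-\zeta_+\ell}$.*

(2) *If $c_{nm}>e^{-\zeta_-\ell}$, then both states lie in cells. If they are also regular, these cells are equal or adjacent.*

PROOF. Let $n,m$ be regular. In the sum defining $O_{nm}$, separate the sites within distance $L$ of both centers from the others. The triangle inequality for $\gamma$ gives

$$O_{nm}\le|\Lambda_L|e^{4t-2\gamma(y_n-y_m)}+2e^{t-\mu L}.\tag{4.2}$$

The last term is at most $e^{-(\zeta+1)\ell}$. If $|y_n-y_m|\le L$, the single site $y_m$ gives

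$$O_{nm}\ge e^{-4t-2\gamma(y_n-y_m)}.\tag{4.3}$$

For states in cells $v,v'$ at bounded distance,

$$|2\gamma(y_n-y_m)/\ell+u(a_n,a_m)-w(hv,hv')|\le C(\gamma)h+o(1).\tag{4.4}$$

Adjacency implies $|y_n-y_m|\le(1+\zeta/(2\mu))\ell\le L$. So (1) follows from (1.3), (4.3) and (4.4).

In (2), the bound $O_{nm}\le1$ gives $|a_n|,|a_m|\le\zeta_-+o(1)$, so both states lie in cells. If they are regular, (4.2) gives

$$2\gamma(y_n-y_m)/\ell+u(a_n,a_m)\le\zeta_-+4h+o(1).$$

The cells are thus at bounded distance, and (4.4) gives $w(hv,hv')\le\zeta$ when $C_0$ is large enough. $\square$

4.2. *Stability of the labels.* Give the cell $v$ the label $X_v=0$ if it contains no state, $X_v=2$ if it contains an irregular state, and $X_v=1$ otherwise.

PROPOSITION 4.3. (1) *As $\beta\to\infty$, the finite-dimensional distributions of $(X_v)$ converge to those of i.i.d. Bernoulli variables with parameter $p$.*

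(2) *There are $K_1,c>0$ such that the following holds for large $\beta$ and all integers $R\ge K_1\ell$. Let $V'$ be obtained from $V$ by resampling outside $\Lambda_{2R}$. With probability at least $1-e^{-cR}$, the potentials $V$ and $V'$ give the same label to every cell whose box $bi+[0,b)^d$ has all its sites in $\Lambda_R$.*

PROOF. (1) Let $f$ be Lipschitz, with compact support in $\{|a|\le A\}$. By stationarity, the bound on the density of states and Lemma 2.1,

$$\begin{aligned}\mathbb E\sum_{n,z}\psi_n(z)^2|f(z/\ell,a_n)-f(y_n/\ell,a_n)|&\le C\ell^d\Big\langle\mathbf 1\{|a_n|\le A\}\sum_z\psi_n(z)^2\Big(1\wedge\frac{|z-y_n|}\ell\Big)\Big\rangle\\&\le C\ell^{-1/2}+C\ell^de^{-\kappa\sqrt\ell}.\end{aligned}$$

Hence, by (e), the points $(y_n/\ell,a_n)$ converge to a Poisson process of intensity $\nu$. Since $b/\ell\to h$, the numbers of states in distinct cells converge to independent Poisson variables of mean $\nu h^{d+1}$. By Proposition 3.3, $\mathbb P(X_v=2)\to0$.

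(2) We use level spacing to match eigenfunctions, in the spirit of [12]. Let $\delta=e^{-\kappa R/16}$, and consider the following conditions.

(i) $W_n\le\delta^{-8}$ whenever $y_n\in\Lambda_{4R}$.

(ii) $\sum_{n:y_n\notin\Lambda_{4R}}\|\mathbf 1_{\Lambda_{2R}}\psi_n\|^2\le\delta^8$.

(iii) No interval of length $4\delta$ contains two eigenvalues of $H_{\Lambda_{5R}}$.

(iv) Whenever $y_n\in\Lambda_{4R}$, each coordinate of $x_n-\theta$ is farther than $\delta$ from $\mathbb Z$, the energy $E_n$ is farther than $\delta$ from the endpoints of the energy intervals of the cells, and $|T_n-t|>\sqrt\delta$.

Condition (i) fails with probability at most $CR^d\delta^8$. The sum in (ii) has mean at most $C\sum_{|y|>4R}e^{-\kappa(|y|-2R)}\le C\delta^{16}$. Covering the spectrum by $C/\delta$ overlapping intervals of length $8\delta$ and using (d), we see that (iii) fails with probability at most $CR^{2d}\delta$. By (2.1), (c) and (4.1), condition (iv) fails with probability at most $CR^d\delta^{1/4}$. We may therefore assume (i)–(iv) both for $H$ and for the operator $H'$ with potential $V'$.

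By (i), a state centered in $\Lambda_{4R}$ has norm at most $C\delta^4$ outside $y_n+\Lambda_R$. Suppose two such states of the same operator, say $H$, have energies in $[E-\delta,E+\delta]$. Their restrictions to $\Lambda_{5R}$ then span a two-dimensional space whose nonzero vectors satisfy $\|(H_{\Lambda_{5R}}-E)\varphi\|<2\delta\|\varphi\|$. This contradicts (iii).

Now let $n$ be a state of $H$ lying in a cell, with $y_n\in\Lambda_R$. Then $\|(H'-E_n)\psi_n\|\le C\delta^4$. So the spectral component of $\psi_n$ for $H'$ outside $J=[E_n-\delta,E_n+\delta]$ has norm at most $C\delta^3$. For large $\beta$ we have $J\subset I$. By (i) and (ii), the projection of $\psi_n$ on the states of $H'$ centered outside $\Lambda_{4R}$ has norm at most $C\delta^4$.

By the preceding paragraph, at most one other state of $H'$ has energy in $J$. Hence there is exactly one, say $n'$, and for a suitable choice of sign

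$$\|\psi_n-\psi'_{n'}\|\le C\delta^3,\qquad|E_n-E'_{n'}|\le\delta.$$

By (i), both functions satisfy $\sum_z|z|^2\psi(z)^2\le CR^2$. The Schwarz inequality then gives $|x_n-x'_{n'}|\le CR\delta^3\le\delta$. By (iv), the two states have the same center and lie in the same cell.

Suppose one of them is regular. Its modulus is then at least $e^{-C\ell}$ on $y_n+\Lambda_L$, so the first entries in the definition of $T$ differ by at most $e^{C\ell}\delta$. The same is true of the positive parts of the second entries, since $\log^+$ is Lipschitz. Thus $|T_n-T'_{n'}|\le\sqrt\delta$ if $K_1$ is large. By (iv), both states are regular.

Exchanging the roles of $H$ and $H'$, we conclude that the labels agree. $\square$

4.3. *From finite to infinite volume.* Let $(U_v)$ be i.i.d. uniform variables on $[0,1]$, independent of $V$. Let $M\ge K_1/h$ be an integer, and let $\mathcal B$ be a fixed event determined by $(X_v,U_v)_{v\in\Lambda_{3M}}$. Call $z\in\mathbb Z^d$ *bad* if the translate of $\mathcal B$ by $Mz$ occurs, and *good* otherwise.

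A $*$-path is a path with steps of sup norm one. Let $\mathcal R_z$ be the supremum of the distances from $z$ reached by $*$-paths of bad sites starting at $z$, with $\mathcal R_z=0$ for good $z$.

LEMMA 4.4. *There are $\delta_*,C_*>0$, depending only on $d$, with the following property. If $\delta\le\delta_*$ and $\mathcal B$ has probability less than $\delta$ under i.i.d. Bernoulli$(p)$ labels, then for all large $\beta$*

$$\mathbb P(z\text{ is bad},\ \mathcal R_z\ge r)\le C_*\delta(1+r)^{-10},\qquad r\ge0.\tag{4.5}$$

PROOF. The recursion is of the type used in [13]. By Proposition 4.3(1), $\mathbb P(\mathcal B)\le\delta$ for large $\beta$.

For $r\ge10$, apply Proposition 4.3(2) with $R=\lfloor rMb/2\rfloor$, and fix the resampled values by Fubini's theorem. We obtain an event $\mathcal B^r$ that depends only on $V$ in $\Lambda_{rMb}$ and on $(U_v)_{v\in\Lambda_{3M}}$. For large $\beta$, uniformly in $r\geq10$,

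$$\mathbb P(\mathcal B\,\triangle\,\mathcal B^r)\le e^{-cR}\le\delta e^{-r}.$$

Let $\pi(r)$ be the probability of a bad $*$-path from $\Lambda_r$ to $\Lambda_{2r}^c$. Cover each of the spheres $\{|z|=10r\}$ and $\{|z|=20r\}$ by boundedly many boxes $z+\Lambda_r$ centered on that sphere. A path counted by $\pi(10r)$ produces two translates of the event defining $\pi(r)$, with centers at distance at least $10r$. These become independent when $\mathcal B$ is replaced by $\mathcal B^r$, at a cost $Cr^d\delta e^{-r}$. Hence, with $C_1=C_1(d)$,

$$\pi(10r)\le C_1\big(\pi(r)^2+\delta r^{-10}\big),\qquad\pi(10)\le C_1\delta.$$

Put $A=2\cdot10^{10}C_1$. If $A^2\delta\le1$, induction gives $\pi(r)\le A\delta r^{-10}$ for $r=10^k$, $k\geq 1$. This implies (4.5). $\square$

**5. Proof of Theorem 1.1: Lower bound on $\sigma(\beta)$ by comparison with a nearest-neighbor network.** Let $d\ge2$ and $\zeta>\zeta_c$, so that $p>p_c$. Call a cell *open* if $X_v=1$, and identify $\mathbb Z^2$ with $\mathbb Z^2\times\{0\}^{d-2}$.

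Fix $\delta\le\delta_*$ with $C_*\delta\le1/6$. Take $M\ge K_1/h$, the event $\mathcal A$ and the cells $v_z$ from Proposition A.1. Apply Lemma 4.4 with $\mathcal B=\mathcal A^c$. Constants may now depend on $M$.

5.1. *The coarse network.* Let $g$ be a bounded observable and put $f_n=x_n^{(1)}+g_n$. Represent each open cell by its state of lowest energy. For good $z\in\mathbb Z^2$, let $\Phi(z)$ be the value of $f$ at the representative of $v_z$. Then

$$|\Phi(z)-Mb\,z_1|\le B\tag{5.1}$$

for a deterministic $B=B(g,\beta)<\infty$.

For an edge $e=\{z,z'\}$ of $\mathbb Z^2$, put $Y_e=|\Phi(z)-\Phi(z')|$ if both ends are good, and $Y_e=0$ otherwise. In the first case, $v_z$ and $v_{z'}$ are joined by a self-avoiding path of open cells in $Mz+\Lambda_{4M}$. Its length is bounded independently of $\beta$. The Schwarz inequality and Lemma 4.2(1) give

$$Y_e^2\le Ce^{\zeta_+\ell}\sum_{n:\,y_n\in Mbz+\Lambda_{5Mb}}\ \sum_mc_{nm}(f_m-f_n)^2.$$

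Thus $\mathbb EY_e^2\le C\ell^de^{\zeta_+\ell}\mathcal E(g)$.

Write $k$ for the site $(k,0)$. Let $S_k$ be the sum of $Y_e$ over the edges of $\mathbb Z^2$ with both ends within distance $\mathcal R_k+1$ of $k$. Applying the Schwarz inequality to each term and using (4.5), we get

$$\mathbb ES_k\le C\big(\ell^de^{\zeta_+\ell}\mathcal E(g)\big)^{1/2}.\tag{5.2}$$

5.2. *A path along the axis.* Let $\Omega_0$ be the event that $0$ is good and every bad $k\ge1$ satisfies $\mathcal R_k<k-1$. By (4.5), $\mathbb P(\Omega_0)\ge1/2$.

We claim that on $\Omega_0$, for every $N$, a nearest-neighbor path of good sites joins $0$ to a site $k\ge N$ of the axis, using only edges counted in $S_0,\dots,S_N$.

Suppose the path has reached $k<N$. If $k+1$ is good, add the edge $\{k,k+1\}$. Otherwise consider the bad $*$-cluster of $k+1$ in $\mathbb Z^2$, which is finite. It is surrounded by a nearest-neighbor circuit of good sites that are $*$-adjacent to it ([17], Chapter 2). This circuit lies within distance $\mathcal R_{k+1}+1<k+1$ of $k+1$. So $0$ is outside the circuit, while $k$ is on it or inside it. The path therefore meets the circuit, and we can follow the circuit to a site of the axis to the right of $k+1$. This proves the claim.

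After erasing loops, (5.1) gives $MbN-2B\le\sum_{k=0}^NS_k$ on $\Omega_0$. Take expectations, use (5.2), divide by $N$ and let $N\to\infty$. The result is

$$Mb/2\le C\big(\ell^de^{\zeta_+\ell}\mathcal E(g)\big)^{1/2}.$$

Since $C$ does not depend on $g$,

$$\sigma(\beta)\ge c\,\ell^{2-d}e^{-(\zeta+C_0h)\ell}.$$

Letting $\beta\to\infty$, then $h\downarrow0$, then $\zeta\downarrow\zeta_c$, we obtain $\liminf\ell^{-1}\log\sigma(\beta)\ge-\zeta_c$.

**6. Proof of Theorem 1.1: Upper bound on $\sigma(\beta)$.** Let $d\ge1$ and $\zeta<\zeta_c$, so that $p<p_c$. We use the cluster form [9] of the test function of [6], Section 5.

Say that $n$ and $m$ are *linked* if $c_{nm}>e^{-\zeta_-\ell}$ and $|y_n-y_m|\le L$. Let $\mathcal C(n)$ be the cluster of $n$ in the graph of links.

6.1. *Size of the clusters.* Let $\mathcal B$ be the event that either some cell in $\Lambda_{3M}$ has label $2$, or a path of cells with label $1$ inside $\Lambda_{3M}$ joins $\Lambda_M$ to $\Lambda_{2M}^c$.

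In subcritical site percolation on a quasi-transitive graph, the cluster size has an exponential tail [4]. So the Bernoulli probability of $\mathcal B$ is less than $\delta_*$ for large $M$. Fix such an $M\ge K_1/h$, large enough that also $Mb\ge L+b$ for large $\beta$, and apply Lemma 4.4.

Assign the state $n$ to the block $z=\lfloor y_n/(Mb)\rfloor$. Linked states have equal or $*$-adjacent blocks. Suppose the centers of a cluster have diameter greater than $5Mb$. By Lemma 4.2(2), all its states lie in cells. From any of them, with block $z$, a chain of links leads from a cell in $Mz+\Lambda_M$ to a cell outside $Mz+\Lambda_{2M}$. Stopped at its first exit, the chain stays in $Mz+\Lambda_{3M}$. By Lemma 4.2(2) again, $z$ is bad.

Consequently, if $y_n=0$, the centers of $\mathcal C(n)$ have diameter at most

$$\Delta=5Mb(1+\mathcal R_0),\qquad\text{and}\qquad\mathbb E\Delta^8\le C\ell^8.\tag{6.1}$$

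6.2. *The test function.* Define the observable

$$g_n=\min_{m\in\mathcal C(n)}x_m^{(1)}-x_n^{(1)}.$$

If $y_n=0$, then $|g_n|\le\Delta+4$. Lemma 2.1 and (6.1) give $\langle g_n^4\rangle\le C\ell^4$. By Lemma 2.1 and the symmetry noted after (2.2),

$$\Big\langle\sum_mc_{nm}(|x_n-x_m|^2+g_n^2+g_m^2)\Big\rangle<\infty.$$

Truncation and dominated convergence therefore show that $\sigma(\beta)\le\mathcal E(g)$.

The quantity $x_n^{(1)}+g_n$ is constant on clusters, so linked pairs do not contribute to $\mathcal E(g)$. By symmetry,

$$\sigma(\beta)\le3\Big\langle\sum_{m\text{ not linked to }n}c_{nm}\big(|x_n-x_m|^2+g_n^2\big)\Big\rangle=3(A_1+A_2),$$

where $A_1$ contains the terms with $|y_n-y_m|\le L$ and $A_2$ the others.

In $A_1$ we have $c_{nm}\le e^{-\zeta_-\ell}$. Hölder's inequality, Lemma 2.1 and (6.1) yield

$$A_1\le Ce^{-\zeta_-\ell}\,\mathbb E\Big[N_0(L^2+\Delta^2)\sum_{y\in\Lambda_L}N_y\Big]\le C\ell^{d+2}e^{-\zeta_-\ell}.$$

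For $A_2$, put $Z_n=\sum_{m:|y_n-y_m|>L}O_{nm}$. Then $Z_n\le1$, and $\langle Z_n\rangle\le Ce^{-\kappa L/2}$ by (2.3). Using (2.3) also for the term $|x_n-x_m|^2$, we get

$$A_2\le\beta^{k_0}\big(Ce^{-\kappa L/4}+\langle Z_n\rangle^{1/2}\langle g_n^4\rangle^{1/2}\big)\le C\beta^{k_0}\ell^2e^{-(\zeta+1)\ell}.$$

Thus $\limsup\ell^{-1}\log\sigma(\beta)\le-\zeta+C_0h$. Let $h\downarrow0$ and then $\zeta\uparrow\zeta_c$. For $d=1$ this proves part (ii) of Theorem 1.1. Together with Section 5, it proves part (i). $\square$

## APPENDIX: A FINITE-SIZE CRITERION FOR SUPERCRITICAL PERCOLATION

Consider Bernoulli site percolation on $\mathbb G$, with $d\ge2$ and $p_c<p<1$, together with the independent uniform variables $(U_v)$. The first two steps below adapt the renormalization of Grimmett and Marstrand [14], without seeds as in Martineau and Tassion [19]. Related crossing estimates for the Miller–Abrahams network are proved in [10].

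PROPOSITION A.1. *For every $\delta>0$ there are arbitrarily large $M$, an event $\mathcal A$ and a random cell $v_0\in\Lambda_{3M}$ with the following properties.*

(1) *Both $\mathcal A$ and $v_0$ are determined by the variables in $\Lambda_{3M}$. The cell $v_0$ is open on $\mathcal A$, and $\mathbb P(\mathcal A)>1-\delta$.*

(2) *Let $\mathcal A_z,v_z$ be the translates by $Mz$. In every configuration, if $z\sim z'$ in $\mathbb Z^2$ and both $\mathcal A_z$ and $\mathcal A_{z'}$ occur, then $v_z$ and $v_{z'}$ are joined by an open path in $Mz+\Lambda_{4M}$.*

PROOF. Let $r_*$ be the spatial range of $\mathbb G$. Choose $p_c<p_0<p_1<p$ and $p_2\in(0,p_0]$ with $p_0+324p_2\le p_1$. Put $\alpha=\log(1-p_2)/\log(1-p_0)\in(0,1]$, and fix $\varepsilon>0$ with $(3\varepsilon)^\alpha\le1/4$.

*Step 1: reaching a neighboring box.* In this step the parameter is $p_0$. The probabilities of the events $\{v\leftrightarrow\infty\}$ are bounded below. Their covariances tend to zero with the distance, by approximation with local events. By Chebyshev's inequality there is $k$ such that any set of $k$ cells meets an infinite cluster with probability at least $1-\varepsilon$.

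Choose $m\ge k(r_*+1)$ so large that $\Lambda_m$ meets an infinite cluster with probability at least $1-\varepsilon^{d2^d}$. For $N'>m+r_*$, the shell $\Lambda_{N'}\setminus\Lambda_{N'-r_*}$ is the union of the $d2^d$ pieces

$$\Pi=\{x\in\Lambda_{N'}:\ s_ix_i>N'-r_*,\ \ s_jx_j\ge0\ \text{for all }j\},\qquad i\le d,\ s\in\{\pm1\}^d.$$

By symmetry and Harris' inequality, $\Lambda_m$ is joined to any given piece inside $\Lambda_{N'}$ with probability at least $1-\varepsilon$.

The infinite cluster is a.s. unique, since $\mathbb G$ is connected, quasi-transitive and amenable [5, 15]. Hence, for large $N'$, with probability at least $1-\varepsilon$, all cells of $\Lambda_m$ that are joined to the shell are joined to each other inside $\Lambda_{N'}$. So any $k$ cells of $\Lambda_m$ include one joined to $\Pi$ inside $\Lambda_{N'}$, with probability at least $1-3\varepsilon$. Fix $N>m+r_*$ such that this holds for all $N'\geq N$.

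For $z\in\mathbb Z^2$ put $Q_z=Nz+\Lambda_{2N}$ and $Q_z^+=Nz+\Lambda_{4N}$. Given $x\in Q_z$ and $z'\sim z$, there is a piece with $x+\Pi\subset Q_{z'}$. Indeed, take a piece in the direction $z'-z$, with $N'=N$ if $(x-Nz)\cdot(z'-z)\ge0$ and $N'=N+r_*$ otherwise. Choose its other signs opposite to those of $x-Nz$. We conclude that

$$\mathbb P_{p_0}(S\leftrightarrow Q_{z'}\text{ in }Q_z^+)\ge1-3\varepsilon\tag{A.1}$$

whenever $S$ contains $k$ cells within distance $m$ of some point of $Q_z$.

*Step 2: crossing a slab.* Fix $A\ge3$ and let $P=[0,Ar]\times[0,r]\times[-4N,4N]^{d-2}$. We claim that at parameter $p_1$, with probability tending to one as $r\to\infty$, an open path in $P$ joins $\{x_1\le r\}$ to $\{x_1\ge(A-1)r\}$.

Let $\mathcal Z=\{z\in\mathbb Z^2:Q_z^+\subset P\}$. Take a $p_0$-percolation $\omega^0$. For each edge $e=\{z,z'\}$ of $\mathcal Z$, take an independent $p_2$-percolation $\omega^e$ on $Q_z^+\cup Q_{z'}^+$. A cell belongs to at most $324$ of these sets, so the union of all the configurations is dominated by $p_1$-percolation.

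We grow a set $S$ of cells, starting from $S_0=P\cap\{x_1\le r/2\}$. Write $\partial S$ for its outer vertex boundary. Initially the left column of $\mathcal Z$ is *active*. As long as possible, pick an untested edge $e=\{z,z'\}$ with $z$ active and $z'$ inactive, and test it as follows.

- If $S\cap Q_{z'}=\varnothing$, add to $S$ the $\omega^e$-open cells of $\partial S\cap Q_z^+$, together with all cells reached from them by $\omega^0$-open paths in $Q_z^+\setminus(S\cup\partial S)$.
- The test succeeds if $S$ now meets $Q_{z'}$. In that case activate $z'$.

At every stage, $\omega^0$ has not been examined outside $S\cup\partial S$, and $S$ meets $Q_z$ for every active $z$. Each cell of $S$ is connected within $S$ to $S_0$. For large $r$ it therefore has $k$ cells of $S$ within distance $m$, and (A.1) applies to $S$.

Condition on the past of a test with $S\cap Q_{z'}=\varnothing$. Let $\Gamma$ be the set of cells in $\partial S\cap Q_z^+$ from which $Q_{z'}$ can be reached by a path whose other cells, if any, are $\omega^0$-open and lie in $Q_z^+\setminus(S\cup\partial S)$. The test fails with probability $\mathbb E(1-p_2)^{|\Gamma|}$.

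Complete $\omega^0$ by fresh $p_0$-variables on $S\cup\partial S$. An open path from $S$ to $Q_{z'}$ in $Q_z^+$ contains an open cell of $\Gamma$, namely its last cell in $S\cup\partial S$. Hence (A.1) gives $\mathbb E(1-p_0)^{|\Gamma|}\le3\varepsilon$. By Jensen's inequality,

$$\mathbb E(1-p_2)^{|\Gamma|}\le(3\varepsilon)^\alpha\le1/4.$$

The final active set therefore dominates the cluster of the left column in bond percolation on $\mathcal Z$ with parameter $3/4$. The rectangle $\mathcal Z$ has bounded aspect ratio, so this cluster reaches the right column with probability tending to one [17]. All cells of $S\setminus S_0$ are open in the union of the configurations, and the claim follows.

*Step 3: gluing the crossings.* Return to parameter $p$, and call an open cell *red* if $U_v\le p_1/p$. The red cells form a $p_1$-percolation. Given them, the other cells are independently open with probability $(p-p_1)/(1-p_1)>0$.

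Let $M=2qr$, with integers $q,r$ to be chosen. To the edge $\{0,e_1\}$ of $\mathbb Z^2$ attach the $q$ strips

$$[-r,2M+r]\times[2ir,(2i+1)r]\times[-4N,4N]^{d-2},\qquad0\le i<q.$$

In each strip select a red path from $\{x_1\le0\}$ to $\{x_1\ge2M\}$, if there is one, by a fixed rule that depends only on the red cells of the strip. Translating by $Mz$ and exchanging the first two coordinates attaches such a family to every edge of $\mathbb Z^2$.

Let $\mathcal A$ be the event that all $4q$ paths of the four edges at $0$ exist and are joined to each other by open paths in $\Lambda_{3M}$. Let $v_0$ be the first cell of the first path of $\{0,e_1\}$, or a fixed cell if that path does not exist. Neighboring sites share a family of paths, so (2) holds.

To estimate $\mathbb P(\mathcal A)$, condition on the red cells and suppose that all the paths exist. Take one horizontal and one vertical family at $0$. The planar projections of the $i$th horizontal path and the $j$th vertical path, drawn as polygonal lines, intersect in the square

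$$[2jr,(2j+1)r]\times[2ir,(2i+1)r].$$

Near this intersection the two paths can be connected by a path of $\mathbb G$ whose length is bounded independently of $q$ and $r$. For large $r$ these $q^2$ connectors are disjoint. They are thus independently open, each with probability at least some $c>0$ that does not depend on $q$ or $r$.

The complete bipartite graph $K_{q,q}$, with edges retained independently with probability $c$, is connected with probability tending to one as $q\to\infty$. Choose $q$ so that this probability exceeds $1-\delta/8$. By Step 2, for all large $r$ the $4q$ paths exist with probability greater than $1-\delta/2$. There are four pairs of families, so $\mathbb P(\mathcal A)>1-\delta$. $\square$
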